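\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ldim}{\mathsf{Ldim}}
\newcommand{\Sampler}{\mathsf{Sampler}}
\newcommand{\Adversary}{\mathsf{Adversary}}

\title{The Optimal Size of an Adversarially Robust Sample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How large must a sample be to represent a stream whose elements are chosen by an adversary who watches the sample? Ben-Eliezer and Yogev proved that $O(\log|\R|/\eps^2)$ random elements give an $\eps$-approximation with respect to a set system $(U,\R)$. Alon et al.\ replaced $\log|\R|$ by the Littlestone dimension $d$, and asked whether the resulting bound is tight for every set system.

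We show that as $\eps\to0$ it is tight for none, and we determine the optimal size for every fixed $d$, up to a constant factor. When the sampler's decisions are irrevocable, as in Bernoulli sampling, the optimal size is
\[
\Theta_d\big(\eps^{-2+2^{1-2^d}}\big),
\]
that is, $\eps^{-3/2},\eps^{-15/8},\eps^{-255/128},\ldots$ for $d=1,2,3,\ldots$. When the sampler may delete elements, as in reservoir sampling, it is $\Theta_d(\eps^{-2+2/(d+1)})$. Both upper bounds are attained by deterministic samplers that never fail, and both lower bounds hold for all randomized samplers. For irrevocable samplers we also show that the worst-case size is $\Theta(d/\eps^2)$ as soon as $d\ge 1+\log_2\log_2\log_2(1/\eps)$.
\end{abstract}

\section{Introduction}

A small sample can often stand in for a large data set. The classical guarantees for sampling assume that the data is fixed before the sample is drawn. This assumption fails when the source of the data reacts to the sampler, and Ben-Eliezer and Yogev~\cite{BY20} introduced a model for that situation.

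\paragraph{The adversarial environment.}
Two players interact for $n$ rounds. In each round $\Adversary$ submits an element of a universe $U$, and $\Sampler$ updates its sample in full view of $\Adversary$. The final sample $S$ should represent the stream $X$ in the following sense, where $d_R(X)$ is the fraction of the elements of $X$ that lie in $R$.

\begin{definition}
A non-empty subsequence $S$ of $X$ is an \emph{$\eps$-approximation} of $X$ with respect to $\R\subseteq 2^U$ if $|d_R(S)-d_R(X)|\le\eps$ for all $R\in\R$.
\end{definition}

A sampler is \emph{$(\eps,\delta)$-robust} if it achieves this with probability at least $1-\delta$ against every adversary. It is \emph{irrevocable} if it never deletes an element from its sample.

\paragraph{Bernoulli and reservoir sampling.}
The main theorem of~\cite{BY20} states that both of these samplers are robust with sample size $O((\ln|\R|+\ln(1/\delta))/\eps^2)$. Alon, Ben-Eliezer, Dagan, Moran, Naor and Yogev~\cite{ABDMNY21} improved the size to
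\begin{equation}\label{eq:old}
O\big((d+\ln(1/\delta))/\eps^2\big),
\end{equation}
where $d=\Ldim(\R)\le\log_2|\R|$ is the Littlestone dimension. They also proved that a size independent of $n$ is possible only when $d$ is finite. To our knowledge, \eqref{eq:old} is the best general bound in the literature; see the survey~\cite{WZ26}.

Samplers that ignore the values of the elements need size $\Omega(1/\eps^2)$ even for a single set. For unrestricted samplers, \cite{ABDMNY21} gives a lower bound of $\Omega(d/\eps^2)$ for particular families, in a regime where $d$ grows with $1/\eps$, and asks whether \eqref{eq:old} is tight for every family. This leads to the question we study.
\begin{center}
\emph{What is the smallest sample that can be made robust against an adaptive adversary?}
\end{center}

\paragraph{Attacking an arbitrary sampler.}
A toy problem shows where new exponents come from. Integers arrive one by one, and each must at once be colored $\pm1$. The sum $h$ of all colors, and the sum $h_a$ of the colors of the copies of each integer $a$, must stay in $[-D,D]$. Let $\Adversary$ always submit the current value of $h$. Expanding $h^2$ round by round gives $h^2=n+2\sum_a a h_a$, so $D=\Omega(n^{1/3})$. Random colors give about $\sqrt n$. We will see that $n^{1/3}$ is the truth, and that every system of finite Littlestone dimension admits an exponent below $1/2$.

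\subsection{Our Results}

The \emph{size} of a sampler is the largest number of elements that its sample ever contains.

\begin{theorem}\label{thm:UB}
For every $d\ge1$ there is a constant $C_d$ such that the following holds for all $0<\eps<1$, all set systems with $\Ldim(\R)\le d$, and all stream lengths $n$.
\begin{enumerate}
\item There is a deterministic irrevocable $(\eps,0)$-robust sampler of size at most $C_d\,\eps^{-2+2^{1-2^d}}$.
\item There is a deterministic $(\eps,0)$-robust sampler with deletions of size at most $C_d\,\eps^{-2+2/(d+1)}$.
\end{enumerate}
\end{theorem}

Thus \eqref{eq:old} improves by a power of $\eps$ for every set system to which it applies. The two parts are proved in Sections~\ref{sec:main} and~\ref{sec:del}.

\paragraph{Lower bounds.}
Both parts are optimal up to the value of $C_d$.

\begin{theorem}\label{thm:LB}
There is an absolute constant $c>0$ with the following property. Let $d\ge1$, $0<\eps\le10^{-3}$ and $0\le\delta<1$. In each case below there is a set system with $\Ldim(\R)\le d$ for which, at some stream length, no sampler of the stated kind and of size $k$ is $(\eps,\delta)$-robust.
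\begin{enumerate}
\item Irrevocable samplers with $k<c\,\eps^{-2+2^{1-2^d}}$.
\item Irrevocable samplers with $k<c\,d/\eps^2$, provided that $d\ge1+\log_2\log_2\log_2(1/\eps)$.
\item Arbitrary samplers with $k<c\,\eps^{-2+2/(d+1)}$.
\end{enumerate}
\end{theorem}

The first two parts are proved in Section~\ref{sec:attack}. The third is a standard bound that uses a fixed stream, and we include it in Section~\ref{sec:del} for completeness. It shows that a sampler with deletions does as well, in the worst case, as one that knows the whole stream in advance.

\paragraph{Comparison to random sampling.}
As in~\cite{ABDMNY21}, we count only the elements of the sample, and $n$ is known in advance. Our samplers consult the history of the game, and we do not claim that they are efficient. The history can be limited to \eqref{eq:old} elements, at the price of failure probability $\delta$, by first passing the stream through the uniform sampler of~\cite{ABDMNY21}. Our constant $C_d$ comes from Ramsey's theorem and is very large. For irrevocable samplers we therefore leave open the exact order when $d$ is unbounded but below $\log_2\log_2\log_2(1/\eps)$.

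\subsection{Applications of Our Results}

\paragraph{Heavy hitters.}
Singletons have Littlestone dimension $1$. An irrevocable sample of size $O(\eps^{-3/2})$ therefore preserves all frequencies up to $\eps$, over any universe. The case $t=1$, $r=0$ of Lemma~\ref{lem:attack} shows that this is optimal over an infinite universe.

\paragraph{Range queries.}
Hyperplanes in a $d$-dimensional affine or projective space over any field have Littlestone dimension at most $d$. For example, to estimate the fraction of the stream on every line of the plane, $O(\eps^{-15/8})$ points suffice without deletions, and $O(\eps^{-4/3})$ suffice with them.

\subsection{Related Work}

\paragraph{Online discrepancy.}
For the carpool problem, the exponent $1/3$ is due to Ajtai et al.~\cite{AANRSW98} (lower bound) and Bansal et al.~\cite{BPSS26} (upper bound). Wengiel~\cite{Wen26} uses a mixed-radix forcing strategy to prove lower bounds with exponent $\alpha_s=(2^{s-1}-1)/(2^s-1)$ for balancing $s$-sparse vectors. Our attack is a sampling version of that kind of strategy, and we claim no novelty for the radix encoding. Our main lemma is an upper bound with exponent $\alpha_{2^d}$ that needs no sparsity.

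\paragraph{Static approximations.}
The exponent $2-2/(d+1)$ and the method of repeated halving come from Matou\v{s}ek, Welzl and Wernisch~\cite{MWW93} and Matou\v{s}ek~\cite{Mat95}. Our sampler with deletions runs the random walk of Lovett and Meka~\cite{LM15} on a bounded buffer of fractional weights, in the manner of B\'ar\'any and Grinberg~\cite{BG81}.

\paragraph{Littlestone classes.}
Section~\ref{sec:main} uses finite versions of Shelah's local rank and of indiscernible trees~\cite{She90}. Hatami and Lalov~\cite{HL26} recently bounded the dual Littlestone dimension by $2^{O(d)}$. We need the exact value $2^d-1$ for a coarser rank. Lemma~\ref{lem:pack} combines the fractional covers of~\cite{ABDMNY21} with an idea of Shao and Tao~\cite{ST26}: until its target is identified, an optimal learner makes at most $d-1$ mistakes.

\subsection{Paper Organization}
Sections~\ref{sec:model} and~\ref{sec:prelim} give the model and the known results we use. Section~\ref{sec:main} constructs the irrevocable sampler, and Section~\ref{sec:attack} gives the matching attack. Section~\ref{sec:del} treats deletions.

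\section{The Adversarial Model for Sampling}\label{sec:model}

Both players know $n$, $\eps$ and $(U,\R)$. Elements submitted in different rounds count as different elements of the stream, even when they are equal in $U$.

\paragraph{Rules of the game.} Initially $S_0$ is empty. In round $i=1,\dots,n$:
\begin{enumerate}
\item $\Adversary$, knowing all previous moves, submits $x_i\in U$.
\item $\Sampler$, knowing all previous moves, chooses $S_i\subseteq S_{i-1}\cup\{x_i\}$.
\end{enumerate}
The sampler has size $k$ if always $|S_i|\le k$, and is irrevocable if always $S_{i-1}\subseteq S_i$. It wins if $S=S_n$ is an $\eps$-approximation of $X=(x_1,\dots,x_n)$.

We also use a coloring game, in which a \emph{painter} answers $x_i$ with a color $\chi_i\in\{\pm1\}$. For a set $G$ of rounds we write $\chi(G)=\sum_{i\in G}\chi_i$. The following standard observation (compare~\cite{BBKTW94}) applies to both games.

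\begin{lemma}\label{lem:det}
Fix $n$ and a winning condition on the transcript. If against every deterministic adversary some randomized strategy wins with positive probability, then a single deterministic strategy wins against all adversaries.
\end{lemma}
\begin{proof}
By backward induction, one of the players has a deterministic strategy that wins every play. By assumption, that player is not $\Adversary$.
\end{proof}

\section{Technical Preliminaries}\label{sec:prelim}

We identify sets with their indicator functions. In Sections~\ref{sec:main} and~\ref{sec:del}, asymptotic notation hides constants that depend only on $d$.

A complete binary tree with a point at each internal node is \emph{shattered} if, for every root-to-leaf path, some $R\in\R$ contains exactly those points of the path at which it turns right. The \emph{Littlestone dimension} is the largest depth of a shattered tree. It is at least the VC-dimension.

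Littlestone's learner~\cite{Lit88} keeps a class $V$, initially $\R$. On a point $x$ it predicts a label $b$ that maximizes the dimension of $\{R\in V:R(x)=b\}$, where the empty class has dimension $-1$. After a mistake, and only then, it restricts $V$ to the sets with the correct label. Each mistake lowers $\Ldim(V)$. Enumerating the rounds of the mistakes gives the next lemma. A \emph{predictor} is a map $\pi$ from finite sequences of points to $\{0,1\}$, and it \emph{traces} a set $R$ on a stream if $\pi(x_1,\dots,x_s)=R(x_s)$ for all $s$.

\begin{lemma}[\cite{BPS09}]\label{lem:trace}
If $\Ldim(\R)\le d$, there is a family of at most $(n+1)^d$ predictors such that, on every stream of length at most $n$, every $R\in\R$ is traced by one of them.
\end{lemma}

\begin{lemma}[Standard maximal inequalities; see \cite{McD98,RY99}]\label{lem:mart}
\leavevmode
\begin{enumerate}
\item[(a)] A positive supermartingale reaches $\lambda$ times its initial value with probability at most $1/\lambda$.
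\item[(b)] Let $\chi_s\in\{\pm1\}$ be adapted, and let $c_s\in\{0,\pm1\}$ be predictable with $\sum_s|c_s|\le L$. The probability that some partial sum of $c_s(\chi_s-\E[\chi_s\mid\mathrm{past}])$ reaches $\lambda$ in absolute value is at most $2e^{-\lambda^2/(2L)}$.
\item[(c)] Let $Z$ be a continuous martingale with quadratic variation $\langle Z\rangle$. The probability that $|Z_u-Z_0|\ge\lambda$ and $\langle Z\rangle_u\le V$ at some time $u$ is at most $2e^{-\lambda^2/(2V)}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Offline rounding]\label{lem:round}
Let $\Ldim(\R)\le d$. Weights in $[0,1]$ on $k$ elements can be rounded to $\{0,1\}$ so that the weight of every set in $\R\cup\{U\}$ changes by $O_d(k^{1/2-1/(2d)})$.
\end{lemma}
\begin{proof}
By~\cite{LSV86}, the error can be made at most a constant times the hereditary discrepancy. For $d\ge2$, a system on $k$ elements with shatter function $O(m^d)$ has discrepancy $O(k^{1/2-1/(2d)})$~\cite{Mat95}. For $d=1$, every point belongs to at most one set or is missed by at most one set. Let $C$ consist of the points of the second kind. The sets $R\triangle C$ are pairwise disjoint, so the elements can be ordered to make $C$ and all the sets $C\setminus R$ and $R\setminus C$ intervals. Alternating colors then gives discrepancy at most $3$.
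\end{proof}

We pass from counts to densities as follows. Suppose that $w>0$ and $\gamma<1$. Then
\begin{equation}\label{eq:dens}
\big|w|S\cap R|-|X\cap R|\big|\le\gamma|X|\ \text{ for all }R\in\R\cup\{U\}
\quad\Longrightarrow\quad S\text{ is a $2\gamma$-approximation of }X,
\end{equation}
because $w|S\cap R|/|X|$ is within $\gamma$ of both $d_R(X)$ and $d_R(S)$.

\section{Irrevocable Sampling: Main Technical Result}\label{sec:main}

Fix a set system with $\Ldim(\R)\le d$, and put
\[
t=2^d-1,\qquad \theta_j=\frac{2^j-1}{2^{j+1}-1}<\frac12\quad(j\ge0).
\]

\begin{lemma}\label{lem:main}
There are a constant $C=C(d)\ge1$ and a deterministic painter such that $\big|\sum_{s\le m}\chi_sR(x_s)\big|\le Cm^{\theta_t}$ for every stream, every $m\ge1$ and every $R\in\R\cup\{U\}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:UB}, part 1]
Write $\theta=\theta_t$ and $k=\lceil(8C/\eps)^{1/(1-\theta)}\rceil$, and note that $1/(1-\theta)=2-2^{-t}$. If $n<k$, keep everything. Otherwise choose $L$ with $k\le n/2^L<2k$. Run $L$ painters in series: $X^{(0)}=X$, and $X^{(l+1)}$ consists of the elements of $X^{(l)}$ that its painter colors $+1$. The sample is $S=X^{(L)}$. Each element's membership is decided on arrival.

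We claim that $\big|2^l|X^{(l)}\cap R|-|X\cap R|\big|\le\eps n/2$ for all $l\le L$ and $R\in\R\cup\{U\}$. If this holds for all $i<l$, then $|X^{(i)}|\le2n/2^i$ for these $i$. By telescoping, the left side for $l$ is at most
\[
\sum_{i<l}2^iC(2n/2^i)^\theta\le4Cn(n/2^L)^{\theta-1}\le\eps n/2 .
\]
By \eqref{eq:dens}, $S$ is an $\eps$-approximation. Its size is within a factor $2$ of $n/2^L$, and hence at most $4k$.
\end{proof}

To prove Lemma~\ref{lem:main} we split $U$ into \emph{cells}, which behave like irreducible varieties of dimension at most $t$. On a cell, every $R\in\R$ is constant outside a few cells of lower dimension. The painter colors almost at random, and passes the lower cells that become crowded or unbalanced to recursive painters.

\subsection{Cells}

A \emph{side} is a member of $\R$ or the complement of one. Fix an integer $N\ge1$. A set $V\subseteq U$ is \emph{$0$-rich} if it is non-empty. It is \emph{$(j+1)$-rich} if there are sides $H_1,\dots,H_N$ such that each of the $N$ sets
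\[
(V\cap H_a)\setminus(H_1\cup\dots\cup H_{a-1})
\]
is $j$-rich. A set that is not $j$-rich is \emph{$j$-poor}. By induction on $j$, subsets of $j$-poor sets are $j$-poor.

\begin{lemma}\label{lem:poor}
There is $N=N(d)$ for which $U$ is $2^d$-poor.
\end{lemma}

We prove this in Section~\ref{sec:poor}. For now fix such an $N$, and let $\ell_{t+1}=0$ and $\ell_{j-1}=2\ell_j+N$.

\begin{definition}
For $0\le j\le t$, a \emph{$j$-cell} is an intersection $Q$ of at most $\ell_j$ sides such that, for every side $H$, at least one of $Q\cap H$ and $Q\setminus H$ is $j$-poor. For $0\le j\le t+1$, a \emph{$j$-sliver} is a $j$-poor intersection of at most $2\ell_j$ sides. Two $j$-cells are \emph{close} if their intersection is $j$-rich.
\end{definition}

Thus $0$-slivers are empty, and $U$ is a $(t+1)$-sliver by Lemma~\ref{lem:poor}.

\begin{claim}\label{clm:cells}
(a) For $j\ge1$, every $j$-sliver is a disjoint union of at most $2^N$ $(j-1)$-cells.
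(b) Let $Q,Q'$ be $j$-cells. If they are not close, then $Q\cap Q'$ is a $j$-sliver. If they are close, then $Q\triangle Q'$ is a union of at most $2\ell_j$ $j$-slivers.
\end{claim}
\begin{proof}
(a) Starting from the sliver, split any piece that some side divides into two $(j-1)$-rich parts. If one branch of this process had $N$ splits, the $N$ sides leading off the branch would show that the sliver is $j$-rich. So the process ends with at most $2^N$ pieces, each a $(j-1)$-cell.

(b) The first statement is immediate. Suppose the cells are close, and let $H$ be one of the sides defining $Q'$. Then $Q\cap H\supseteq Q\cap Q'$ is $j$-rich, so $Q\setminus H$ is a $j$-sliver. The union of these slivers is $Q\setminus Q'$. The same holds for $Q'\setminus Q$.
\end{proof}

\subsection{The Painter}

We prove the following by induction on $j=0,\dots,t$.
\begin{quote}
$(*_j)$ For every $j$-cell $P$ there is a deterministic painter such that, on every stream of points of $P$, $\big|\sum_{s\le m}\chi_sR(x_s)\big|=O(m^{\theta_j})$ for all $m\ge1$ and $R\in\R\cup\{U\}$.
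\end{quote}
Lemma~\ref{lem:main} follows by partitioning $U$ into at most $2^N$ $t$-cells and painting each separately.

Every $R$ is constant on a $0$-cell, so alternating colors proves $(*_0)$. Let $j\ge1$. It suffices to achieve the bound $O(n^{\theta_j})$ on all prefixes of a stream of known length $n$, since we can restart on blocks of lengths $1,2,4,\ldots$. We may assume that $n$ is large. By Lemma~\ref{lem:det}, we may also fix a deterministic adversary and use random colors. Set
\[
M=n^{1/(2^{j+1}-1)},\qquad D=n^{\theta_j}=M^{2^j-1},\qquad \beta=\sqrt M/D\le1,
\]
so that $n=MD^2$. For $0\le i<j$ set
\[
M_i=M^{(3/4)\cdot2^{j-i}},\qquad L_i=n/M_i\ge1 .
\]
Then $L_{i-1}=L_i/M_i$ and $L_{j-1}=D^2/\sqrt M$.

\paragraph{The strategy.}
The painter keeps a set $Y$ of \emph{free} rounds. For $V\subseteq U$, let $Y[V]=\{s\in Y:x_s\in V\}$. For each $i<j$ it also keeps a list $\cL_i$ of $i$-cells. All of these start empty. A cell of $\cL_i$ with $i\le j-2$ is \emph{active} from the moment it is listed. The $a$-th cell of $\cL_{j-1}$ has a \emph{group} $G_a\subseteq Y$, initially empty, and becomes active when $|\chi(G_a)|\ge D$. Every active cell of $\cL_i$ has its own painter, given by $(*_i)$. Round $s$ goes as follows.
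\begin{enumerate}
\item If $x_s$ lies in an active cell, the painter of one such cell colors it, and the round ends.
\item Otherwise let $h=\chi(Y)$. Draw $\chi_s$ with mean $0$ if $|h|<D$, and with mean $-\beta\,\mathrm{sign}(h)$ if $|h|\ge D$. Add $s$ to $Y$. If $x_s$ lies in a cell of $\cL_{j-1}$, add $s$ to the group of the first such cell.
\item For each $i<j$: while some $i$-cell $Q$ satisfies $|Y[Q\setminus\bigcup\cL_i]|\ge L_i$, append such a cell to $\cL_i$.
\end{enumerate}
Each appended cell covers at least $L_i$ new free rounds, so $|\cL_i|\le M_i$. We put $G_a=\emptyset$ for $a>|\cL_{j-1}|$. A group stops growing once its cell is active, so $|\chi(G_a)|<D+1$ at all times.

\begin{claim}\label{clm:load}
At the end of every play, $|Y[Q]|=O(L_i)$ for each $i$-cell $Q$ with $i\le j-2$. For each $(j-1)$-cell $Q$ there is $a\le n+1$ with $|Y[Q]\triangle G_a|=O(L_{j-1})$.
\end{claim}
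\begin{proof}
We use induction on $i\le j-1$. Every $i$-sliver $V$ has $|Y[V]|=O(L_i/M_i)$. Indeed, $V$ is empty if $i=0$, and otherwise Claim~\ref{clm:cells}(a) and the induction hypothesis give the bound $O(L_{i-1})$.

Let $Q$ be an $i$-cell, and let $Q_1,Q_2,\ldots$ be the final list $\cL_i$. Let $Q_a$ be the first of them that is close to $Q$, and put $a=|\cL_i|+1$ if there is none. Write $Q'=Q\setminus(Q_1\cup\dots\cup Q_{a-1})$. By Claim~\ref{clm:cells}(b), $Q\setminus Q'$ is a union of at most $M_i$ $i$-slivers, so $|Y[Q\setminus Q']|=O(L_i)$. If no listed cell is close to $Q$, then $|Y[Q']|<L_i$ by step~3, and we are done.

Otherwise, suppose that $Q_a$ was listed in round $s_0$. By step~3, fewer than $L_i$ rounds of $Y[Q']$ precede $s_0$. Also $|Y[Q\triangle Q_a]|=O(L_i)$ by Claim~\ref{clm:cells}(b). It remains to consider free rounds $s>s_0$ with $x_s\in Q'\cap Q_a$. If $i\le j-2$ there are none, since $Q_a$ is active. If $i=j-1$ they all belong to $G_a$. In that case we also have $G_a\setminus Y[Q]\subseteq Y[Q_a\setminus Q]$, which completes the proof.
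\end{proof}

\begin{claim}\label{clm:events}
With probability at least $1/2-o(1)$, the following hold at all times:
\begin{enumerate}
\item[(a)] $|\chi(Y)|\le2D+1$;
\item[(b)] at most $4M$ cells of $\cL_{j-1}$ are active;
\item[(c)] $|\chi(Y[Q])|=O(D)$ for every $(j-1)$-cell $Q$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) Consider a round in which $h=\chi(Y)$ rises from below $D$ to at least $D$. From then until $h$ drops below $D$, the process $e^{\beta h}$ is a supermartingale, because $\cosh\beta-\beta\sinh\beta\le1$. By Lemma~\ref{lem:mart}(a), $h$ rises by a further $D$ in this period with probability at most $e^{-\beta D}=e^{-\sqrt M}$. Summing over starting rounds and both signs gives failure probability at most $2ne^{-\sqrt M}=o(1)$.

(b) Let $b$ be the number of free rounds with nonzero mean. In conditional expectation, a free round increases $h^2$ by $1$ if its mean is zero, and by at most $1-2\beta D$ otherwise. Hence $2\beta D\,\E b\le n$. The corresponding increases of $\sum_a\chi(G_a)^2$ are at most $1$ and $1+2\beta D$, since only groups with $|\chi(G_a)|<D$ grow. At the end, therefore, $\E\sum_a\chi(G_a)^2\le2n=2MD^2$. Each active cell of $\cL_{j-1}$ contributes at least $D^2$ to this sum. By Markov's inequality, (b) fails with probability at most $1/2$.

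(c) A $(j-1)$-cell is an intersection of $O(1)$ sides. By Lemma~\ref{lem:trace}, a fixed family of $n^{O(1)}$ predictors traces all such cells. For a predictor $\pi$ in this family and $a\le n+1$, let
\[
c_s=\mathbf 1[s\in Y]\,\pi(x_1,\dots,x_s)-\mathbf 1[s\in G_a].
\]
This coefficient is determined before $\chi_s$ is drawn, and it vanishes outside $Y$. Let $L=O(D^2/\sqrt M)$ be an integer upper bound from the second part of Claim~\ref{clm:load}. Replace $c_s$ by $0$ once $L$ nonzero coefficients have occurred. The conditional means contribute at most $\beta L=O(D)$ to any partial sum of $c_s\chi_s$. By Lemma~\ref{lem:mart}(b), the remainder stays below $D$ except with probability $2e^{-\Omega(\sqrt M)}$. So with probability $1-o(1)$, all partial sums are $O(D)$ for all pairs $(\pi,a)$.

Given $Q$, take a predictor that traces it and the index $a$ from Claim~\ref{clm:load}. For this pair no coefficient was changed, so the partial sums equal $\chi(Y[Q])-\chi(G_a)$. Since $|\chi(G_a)|<D+1$, part (c) follows.
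\end{proof}

\begin{proof}[Proof of $(*_j)$]
Assume the events of Claim~\ref{clm:events}, and fix a time. For $R\in\R$, one of $P\cap R$ and $P\setminus R$ is a $j$-sliver, and hence a disjoint union of $O(1)$ $(j-1)$-cells. By (a) and (c), $|\chi(Y[R])|=O(D)$. By (a), the same holds for $R=U$.

For each $i<j$, at most $b_i=4M^{2^{j-i}-1}$ cells of $\cL_i$ are active. For $i=j-1$ this is (b), and for $i\le j-2$ it holds because $M_i\le M^{2^{j-i}-1}$. Their painters receive at most $n$ elements in total. By $(*_i)$ and concavity, they contribute
\[
O\big(b_i(n/b_i)^{\theta_i}\big)=O\big(M^{2^{j-i}-1}\cdot M^{2^{j-i}(2^i-1)}\big)=O(D)
\]
to the sum of colors in any set of $\R\cup\{U\}$. Adding these $j$ contributions to that of the free rounds proves $(*_j)$.
\end{proof}

\subsection{Bounding the Richness of the Universe}\label{sec:poor}

We now prove Lemma~\ref{lem:poor}. Let $T=2^d$ and $B=2^{d+2}$, and let $\mathbb T$ be the complete ordered $B$-ary tree of depth $T$. Write $|u|$ for the depth of a node and $u\wedge v$ for the deepest common ancestor of two nodes. Suppose that $U$ is $T$-rich. We first extract a symmetric configuration, and then find a shattered tree of depth $d+1$ in it.

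\begin{claim}\label{clm:tree}
If $N$ is large enough in terms of $d$, we can assign a point to each leaf $x$ of $\mathbb T$ and a set $R_u\in\R$ to each non-root node $u$ so that
\[
R_u(x)=f(|u|,|u\wedge x|)
\]
for a function $f$ with $f(j,j)\ne f(j,j-1)$ for all $j\in[T]$.
\end{claim}
\begin{proof}
Unfolding the definition of richness gives a set $R_\nu\in\R$ for each non-empty string $\nu$ over $[N]$ of length at most $T$, and a point $x_\sigma$ for each $\sigma\in[N]^T$. The set $R_{\mu a}$ takes one value on all $x_\sigma$ with $\sigma$ extending $\mu a$. It takes the opposite value when $\sigma$ extends $\mu a'$ with $a'>a$.

Color each $2T$-subset of $[N]$ by the table of values $R_\nu(x_\sigma)$ for all strings $\nu,\sigma$ over that subset, naming letters by their rank in the subset. The number of colors depends only on $d$. By Ramsey's theorem, there is a homogeneous set of size $|\mathbb T|+2T$. For strings over its first $|\mathbb T|$ letters, $R_\nu(x_\sigma)$ depends only on the order type of $(\nu,\sigma)$: pad the letters used to a $2T$-subset with the last letters.

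Give the non-root nodes of $\mathbb T$ increasing letters from these first $|\mathbb T|$, in depth-first preorder. Identify each node with the string on its path from the root. The order type of a node $u$ and a leaf $x$ is determined by $j=|u|$, by $i=|u\wedge x|$, and, if $i<j$, by whether $x$ lies to the left or to the right of $u$.

Suppose that left and right gave different values for some $i<j$. Fix a node of depth $i$. Take a depth-$j$ node in each of its odd-numbered subtrees and a leaf in each even-numbered one. These $2^{d+1}$ sets act as distinct thresholds on these points. Binary search then yields a shattered tree of depth $d+1$, which is impossible. So $f$ is well defined, and $f(j,j)\ne f(j,j-1)$ by the first paragraph.
\end{proof}

Let $\Lambda$ be a set of pairs (leaf, label in $\{0,1\}$). A \emph{witness} for $j\in[T]$ is a node $u$ of depth $j$ such that $R_u$ agrees with $\Lambda$. We call $j$ \emph{alive} for $\Lambda$ if it has a witness.

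\begin{claim}\label{clm:halve}
Suppose that $1\le|\Lambda|\le d$ and that $J$ is a set of $2m\ge2$ depths alive for $\Lambda$. Then there is a leaf $z$ such that, for each $b\in\{0,1\}$, at least $m$ depths are alive for $\Lambda\cup\{(z,b)\}$.
\end{claim}
\begin{proof}
Call a node \emph{fresh at $w$} if it lies in the subtree of a child of $w$ and that subtree has no labeled leaf. For each internal node $w$ fix a leaf $z_w$ fresh at $w$. For a leaf $w$ let $z_w=w$. Let $J_b(w)$ be the set of $j\in J$ that are alive for $\Lambda\cup\{(z_w,b)\}$. Then $J_0(w)\cup J_1(w)=J$. Moreover,
\begin{equation}\label{eq:fresh}
\text{if $j\in J$ has a witness fresh at $w$, then $j\in J_0(w)\cap J_1(w)$.}
\end{equation}
To see this, note that all depth-$j$ nodes fresh at $w$ take the same values on the labeled leaves, so all are witnesses. They include the depth-$j$ ancestor of $z_w$ and, as $B\ge d+2$, one of its siblings. These two take the different values $f(j,j)$ and $f(j,j-1)$ on $z_w$.

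Next we find a label $b$ and a node $w_0$ with $|J_{1-b}(w_0)|\ge m$, together with a child $w_1$ whose subtree contains labeled leaves, all labeled $b$. If both labels occur in $\Lambda$, let $w_0$ be a deepest node with both labels below it. Choose $b$ with $|J_{1-b}(w_0)|\ge m$, and a child $w_1$ whose subtree contains the label $b$. If only one label $b$ occurs, let $w_0$ be the root and $w_1$ any child whose subtree has a labeled leaf. In this case $J_{1-b}(w_0)=J$. Indeed, if $f(j,0)=b$ then the depth-$j$ nodes fresh at the root are witnesses, and \eqref{eq:fresh} applies. Otherwise no witness for $j$ is fresh at the root, so every witness takes the value $f(j,0)=1-b$ on $z_{w_0}$.

Follow a path from $w_0$ through $w_1$ to a labeled leaf. At that leaf $J_{1-b}$ is empty. Let $w$ be the last node on the path with $|J_{1-b}(w)|\ge m$, and let $w'$ be the next node. At least $m$ depths $j\in J$ satisfy both $j\notin J_{1-b}(w')$ and $j\ne|w'|$. We show that each of them lies in $J_b(w)$, so that $z=z_w$ is as required.

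Let $u$ be a witness for such a $j$. Then $R_u(z_{w'})=b$, and by \eqref{eq:fresh} no witness for $j$ is fresh at $w'$. Suppose that $u$ is a proper descendant of $w'$. As it is not fresh at $w'$, we have $u\wedge z_{w'}=w'$, so $f(j,|w'|)=b$. A depth-$j$ node fresh at $w'$ then takes the correct value $b$ on the labeled leaves below $w'$, and agrees with $u$ on the other labeled leaves. It is thus a witness, which is a contradiction.

So $u$ lies outside the subtree of $w'$. If $u$ is fresh at $w$, then $j\in J_b(w)$ by \eqref{eq:fresh}. If not, then $u\wedge z_w=u\wedge z_{w'}$, so $R_u(z_w)=b$, and again $j\in J_b(w)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poor}]
Place any leaf of $\mathbb T$ at the root of a binary tree. Since $f(j,j)\ne f(j,j-1)$, all $2^d$ depths are alive under either label. Apply Claim~\ref{clm:halve} $d$ times along every branch. At the end of each branch some depth is still alive, so we have built a shattered tree of depth $d+1$. This contradicts $\Ldim(\R)\le d$.
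\end{proof}

\section{An Adaptive Attack on Irrevocable Sampling}\label{sec:attack}

The attack extends the example of the introduction. $\Adversary$ writes the sampler's current surplus in a mixed radix (compare~\cite{Wen26}) and submits its digits.

Fix integers $t\ge1$ and $r\ge0$, and let $\rho=\max\{r,1\}$. The universe consists of the tuples $(a_0,a_1,\dots,a_t)$ in $\{0,\dots,\rho\}\times\mathbb Z^t$. The system $\R_{t,r}$ consists of the sets $R_{j,a}=\{a_j=a\}$ for $j\in[t]$ and $a\in\mathbb Z$, and the sets $T_I=\{a_0\in I\}$ for $I\subseteq[r]$.

\begin{lemma}\label{lem:attack}
There is an absolute constant $c_0>0$ such that the following holds. If $\eps\le10^{-3}$, $k<c_0\rho\,\eps^{-2+2^{-t}}$ and $n=20k$, then some adversary for $\R_{t,r}$ wins every play against every irrevocable sampler of size $k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:LB}, parts 1 and 2]
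Each point lies in at most $t+\lfloor2^{r-1}\rfloor$ sets of $\R_{t,r}$. The root of a shattered tree of depth $d+1$ lies in at least $2^d$ sets. So $\Ldim(\R_{t,r})\le d$ whenever $t+\lfloor2^{r-1}\rfloor<2^d$. For part~1, take $t=2^d-1$ and $r=0$. For part~2, take $t=2^{d-1}-1$ and $r=d$. The assumption on $d$ gives $t\ge1$ and $2^{t+1}\ge\log_2(1/\eps)$, so $\eps^{2^{-t}}\ge1/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:attack}]
In the first $n/2$ rounds $\Adversary$ submits $(0,-1,\dots,-1)$. Let $q\le1/10$ be the fraction of these elements that are kept, and let $m=qn\le2k$. If $m=0$, submitting $z=(0,-2,\dots,-2)$ until the end wins. Assume $m>0$. Let $\zeta_i=1-q$ if $x_i$ is kept and $\zeta_i=-q$ otherwise. Set
\[
D=6\eps m,\qquad A=4D/\rho,\qquad b=\big\lceil(16A)^{1/(2^t-1)}\big\rceil .
\]
Define radices $B_j=2b^{2^{j-1}}$ and place values $P_0=2A$, $P_j=P_{j-1}/B_j$. Then $P_t=2A/(2^tb^{2^t-1})\le1/16$. Since $B_{j+1}P_j=B_jP_{j-1}/2$, we also have
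\begin{equation}\label{eq:weights}
\sum_{j=1}^t\sum_{a=0}^{B_j-1}aP_j\le\frac12\sum_{j=1}^tB_jP_{j-1}\le B_1P_0=4bA .
\end{equation}

\paragraph{The adversarial strategy.}
The second half consists of phases $l=1,\dots,\rho$. Before round $i$, let $g_i$ be the sum of $\zeta$ over the earlier rounds of the current phase. A phase ends as soon as this sum reaches $A$ in absolute value, so $|g_i|<A$. $\Adversary$ writes
\[
g_i+A=\sum_{j=1}^ta_jP_j+\tau_i,\qquad a_j\in\{0,\dots,B_j-1\},\quad0\le\tau_i<P_t,
\]
and submits $(l,a_1,\dots,a_t)$. If all $\rho$ phases end, it submits $z$ in the remaining rounds.

\paragraph{Analysis.}
Suppose that the final sample $S$ is an $\eps$-approximation. The set $R_{1,-1}$ gives $\big||S|-m\big|\le2\eps|S|$, and in particular $|S|\le2m$. For $V\in\R_{t,r}\cup\{U\}$, it follows that
\[
e(V):=\sum_{i:\,x_i\in V}\zeta_i=|S|\,d_V(S)-m\,d_V(X)\qquad\text{satisfies}\qquad|e(V)|\le3\eps|S|\le D .
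\]
Let $h_l$ be the sum of $\zeta$ over phase $l$. Then $\sum_l|h_l|\le2D$. For $r\ge1$, this follows from the sets $T_I$ with $I=\{l:h_l>0\}$ and $I=\{l:h_l<0\}$. For $r=0$, it follows from $h_1=e(U)-e(R_{1,-2})$. Since $\rho A=4D$, not all phases end, so every round of the second half belongs to a phase.

From now on, sums over $i$ range over the second half. By \eqref{eq:weights},
\[
\sum_ig_i\zeta_i=\sum_{j=1}^t\sum_{a=0}^{B_j-1}aP_j\,e(R_{j,a})-A\sum_lh_l+\sum_i\tau_i\zeta_i\ge-4bAD-2AD-\frac m{32}.
\]
Expanding each $h_l^2$, and using $|h_l|\le A+1$, we get
\[
\sum_i\zeta_i^2=\sum_lh_l^2-2\sum_ig_i\zeta_i\le14bAD+2D+\frac m{16}.
\]
On the other hand, $|S|-m/2\ge m/2-D$ elements of the second half are kept, and each has $\zeta_i^2\ge0.81$. So $\sum_i\zeta_i^2\ge0.4m-D$. Substituting $D=6\eps m$ and using $\eps\le10^{-3}$ gives $bA\ge1/(300\eps)$.

This forces $16A>1$, so $b\le2(16A)^{1/(2^t-1)}$ and $(16A)^{2^t/(2^t-1)}\ge8bA\ge1/(40\eps)$. Hence $16A\ge\eps^{-1+2^{-t}}/40$. As $A\le48\eps k/\rho$, this contradicts the bound on $k$ for $c_0=10^{-5}$.
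\end{proof}

\section{Sampling with Deletions}\label{sec:del}

The first bound of the next lemma is a form of Haussler's packing lemma~\cite{Hau95}. The second says that sets with a near neighbor lose one dimension. It lets us control such sets collectively and the isolated sets one by one, which avoids a logarithmic loss.

\begin{lemma}\label{lem:pack}
Let $U$ be finite, $\Ldim(\R)\le d$, $\mu$ a probability measure on $U$, and $0<\eta\le1$. Let $\mathcal P\subseteq\R$ satisfy $\mu(R\triangle R')>64d\eta$ for all distinct $R,R'\in\mathcal P$. Then $|\mathcal P|\le2\eta^{-d}$. If in addition every $R\in\mathcal P$ has some $R'\in\R\setminus\{R\}$ with $\mu(R\triangle R')\le\eta$, then $|\mathcal P|\le2\eta^{-(d-1)}$.
\end{lemma}
\begin{proof}
We may assume that $\eta<1/(64d)$. Draw $q=\lfloor1/(4\eta)\rfloor$ independent points from $\mu$. For $R\in\mathcal P$, run Littlestone's learner on them with labels given by $R$. It makes at most $d$ mistakes, so the $\mu$-errors of its $q$ successive hypotheses have expected sum at most $d$. With probability at least $3/4$, one of them has error at most $4d/q\le32d\eta$. No hypothesis is this close to two members of $\mathcal P$. Given the points, a hypothesis is determined by the positions of the preceding mistakes, so at most $(q+1)^d\le\eta^{-d}$ hypotheses occur. Taking expectations proves the first bound.

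For the second bound, $R$ and its neighbor $R'$ agree on all $q$ points with probability at least $3/4$. In that case both remain in the learner's class, whose dimension therefore stays positive, and there are at most $d-1$ mistakes. So with probability at least $1/2$, $R$ is within $32d\eta$ of one of at most $(q+1)^{d-1}$ hypotheses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UB}, part 2]
Let $k=\lceil C'\eps^{-2d/(d+1)}\rceil$ for a large constant $C'=C'(d)$. We construct a sampler of size $3k$. By Lemma~\ref{lem:det} we may fix a deterministic adversary. It can submit only finitely many points, so we may take $U$ and $\R$ finite. We may also assume that $|\R|\ge2$.

First pass the stream through the sampler of part~1 with error $\eps/2$. Its output $X'$ has length $O(\eps^{-2})=O(k^2)$, within a factor $2$ of a number $\bar m$ known in advance. It suffices to find an $(\eps/2)$-approximation of $X'$. If $\bar m\le k$, keep all of $X'$. Otherwise let $p=k/\bar m$, so that $k/2\le p|X'|\le2k$.

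Each element $x_s$ of $X'$ gets a weight $y_s$, equal to $p$ on arrival. The sample consists of the elements of positive weight. Let $F$ be the set of elements with $0<y_s<1$, and let
\[
Z_R=\sum_s(y_s-p)R(x_s),\qquad \nu_F(R)=\min_{R'\in\R\setminus\{R\}}|F\cap(R\triangle R')|,\qquad \gamma=\frac{k^{1-1/d}}{\ln k}.
\]
Suppose $|F|=k$. For each $r=\gamma,2\gamma,4\gamma,\ldots$ with $r\le k$, take a maximal family of sets with $\nu_F(R)\le r$ whose pairwise Hamming distances on $F$ exceed $64dr$. Let $\mathcal C_F$ consist of these families and the empty set. By Lemma~\ref{lem:pack}, $|\mathcal C_F|=O((k/\gamma)^{d-1}\log k)=o(k)$. Every $R\in\R$ is within distance $128d(\nu_F(R)+\gamma)$ of $\mathcal C_F$ on $F$.

\paragraph{The walk.}
Whenever an arrival makes $|F|=k$, move $(y_s)_{s\in F}$ by a standard Brownian motion in a subspace $W\subseteq\mathbb R^F$, until some weight reaches $0$ or $1$. Here $W$ is the orthogonal complement of the all-ones vector, the members of $\mathcal C_F$, and the currently \emph{frozen} sets, defined below. Time $u$ advances only during these motions. We abort if $u$ reaches $40$ or more than $k/4$ sets are frozen. Until then $\dim W\ge k/2$.

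The motions preserve the total weight. So at most $2k$ elements have weight $1$, and the sample has size at most $3k$. Each $Z_R$ is a continuous martingale that stays constant once $R$ is frozen. Its quadratic variation grows at a rate equal to the squared norm of the projection of $R$ to $W$. Since $W\perp\mathcal C_F$,
\begin{equation}\label{eq:qv}
\mathrm d\langle Z_R\rangle\le128d\,(\mathrm d\tau_R+\gamma\,\mathrm du),\qquad\text{where }\tau_R(u)=\int_0^u\nu_{F(v)}(R)\,\mathrm dv .
\end{equation}
Give each element a mass equal to the time it spent in $F$. The total mass is at most $40k$, and for $R'\ne R$ the mass of $R\triangle R'$ is at least $\tau_R$. By the first bound of Lemma~\ref{lem:pack}, there is $K=K(d)\ge1$ such that, for $0<a\le k$, at most $(Kk/a)^d$ sets ever have $\tau_R\ge a$. With $a_l=8K2^{-l}k^{1-1/d}$, in every play
\begin{equation}\label{eq:count}
\#\{R:\tau_R\text{ reaches }a_l\}\le2^{dl}k/8 .
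\end{equation}

Let $L$ be the least index with $a_L\le\gamma$. For $1\le l\le L$, \emph{stage $l$} of $R$ is the period in which $a_l\le\tau_R<a_{l-1}$. We freeze $R$ permanently when $\tau_R$ reaches $a_0$, or when, during some stage $l$, $Z_R$ has moved by $\Delta_l=K'\sqrt{l\,a_l}$ since the start of that stage. Here $K'=K'(d)$ is a large constant.

\paragraph{The walk rarely aborts.}
The sum $\sum_s(y_s-p)^2$ is unchanged by arrivals, is at most $\sum_sy_s\le2k$, and has drift $\dim W\ge k/2$. So the expected total time is at most $4$, and $u$ reaches $40$ with probability at most $1/10$.

By \eqref{eq:count}, the first freezing rule applies to at most $k/8$ sets. By \eqref{eq:qv} and $a_l>\gamma/2$, the quadratic variation of $Z_R$ in stage $l$ is $O(a_l)$. Conditioned on the history at the start of the stage, Lemma~\ref{lem:mart}(c) shows that the second rule applies with probability at most $2e^{-\Omega(K'^2l)}$. By \eqref{eq:count}, the expected number of sets frozen by this rule is at most
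\[
\sum_{l\ge1}\frac{2^{dl}k}8\cdot2e^{-\Omega(K'^2l)}\le\frac k{80}.
\]
Thus more than $k/4$ sets are frozen with probability at most $1/10$.

\paragraph{The error.}
Until $\tau_R$ reaches $a_L$, the quadratic variation of $Z_R$ is $O(\gamma)$. For each of the $k^{O(1)}$ predictors that Lemma~\ref{lem:trace} provides for $X'$, define a martingale $Z_\pi$ in the same way as $Z_R$. If $\pi$ traces $R$, the two processes and their quadratic variations coincide. Apply Lemma~\ref{lem:mart}(c) and a union bound over predictors. With probability at least $9/10$, every $R$ satisfies $|Z_R|=O(\sqrt{\gamma\ln k})$ until $\tau_R$ reaches $a_L$.

With probability at least $7/10$, then, the walk does not abort and ends with
\[
|Z_R|\le O\big(\sqrt{\gamma\ln k}\big)+\sum_{l=1}^L\Delta_l=O\big(k^{1/2-1/(2d)}\big)\qquad\text{for all }R\in\R .
\]
Also $Z_U=0$. In the last round, round the fractional weights by Lemma~\ref{lem:round}, and let $S$ consist of the elements of weight $1$. By \eqref{eq:dens} with $w=1/p$, the sample $S$ approximates $X'$ with error $O(k^{-1/2-1/(2d)})$. This is at most $\eps/2$ when $C'$ is large.
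\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LB}, part 3]
Choose a prime $q$ between $\eps^{-2/(d+1)}$ and $2\eps^{-2/(d+1)}$. Let $\R$ consist of the hyperplanes of the $d$-dimensional projective space over $\mathbb F_q$. On the rightmost path of a shattered tree, the points are linearly independent and lie in a common hyperplane. So $\Ldim(\R)\le d$.

Let the stream list each of the $n$ points once, where $q^d\le n\le2q^d$. There are also $n$ hyperplanes. The number through one point exceeds the number through two distinct points by $q^{d-1}$. The vector $\mathbf 1_S/|S|-\mathbf 1/n$ has coordinate sum zero, so an $\eps$-approximation $S$ satisfies
\[
\eps^2n\ge\sum_{R\in\R}\big(d_R(S)-d_R(X)\big)^2=q^{d-1}\Big(\frac1{|S|}-\frac1n\Big).
\]
Hence $|S|\ge\min\{n/2,\,1/(4q\eps^2)\}\ge\eps^{-2d/(d+1)}/8$.
\end{proof}

\end{document}
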